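\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\enuma}[1]{\begin{enumerate}[\textup{(}a\textup{)}] #1 \end{enumerate}}
\newcommand{\mf}{\mathfrak}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\bk}{\mathbf k}
\newcommand{\inp}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
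\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Wt}{Wt}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Graded Hecke algebras with arbitrary parameters]{Twisted graded Hecke algebras\\ with arbitrary parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Aubert, Moussaoui and Solleveld classified the simple modules of the twisted graded Hecke algebras that come from cuspidal local systems. We prove such a classification for all twisted graded Hecke algebras: the finite Coxeter group, the complex parameters and the 2-cocycle are arbitrary. The simple modules are the unique simple quotients of standard modules and are canonically in bijection with a twisted extended quotient. We determine which of them are tempered or discrete series.

On the way we obtain a Springer correspondence and Green functions for every finite Coxeter group with every parameter function. This settles the cases of type $F_4$ left open by Solleveld, and it includes $H_3$ and $H_4$. The proofs are uniform and use no sheaves. They rest on a Morita equivalence with a category built from a real hyperplane arrangement.
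\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Graded Hecke algebras govern the representations of affine Hecke algebras, one central character at a time \cite{Lus1}. When such an algebra comes from a cuspidal local system, its simple modules can be found with equivariant homology. This was done by Lusztig \cite{Lus2} for connected groups and by Aubert, Moussaoui and Solleveld \cite{AMS} in general. Their results \cite[Theorems 1, 2 and 3.29]{AMS} say that every simple module is a distinguished quotient of a standard module, that the simple modules are in bijection with a twisted extended quotient, and that temperedness and discrete series can be read from the parameters. These assertions make sense for every algebra with the presentation of \cite[Proposition 2.2]{AMS}. Cuspidal local systems, however, supply only special ratios of parameters, and only Weyl groups. In this paper we remove both restrictions.

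Let $\mf a$ be a Euclidean space, identified with its dual, and put $\mf t=\mf a\otimes_\R\C$. Let $R\subset\mf a$ be a reduced root system, not necessarily crystallographic, with reflection group $W$ and a fixed positive system. Let $\Gamma$ be a finite group that acts orthogonally on $\mf a$, not necessarily faithfully, and preserves the positive roots. Put $\cW=W\rtimes\Gamma$. Let $\natural$ be a 2-cocycle of $\Gamma$ and let $k:R\to\C$ be any $\cW$-invariant function. The twisted graded Hecke algebra is
\[
\HH_k=\cO(\mf t)\otimes\C[\cW,\natural],
\]
where both factors are subalgebras and, for $\xi\in\cO(\mf t)$, simple roots $\alpha$ and $\gamma\in\Gamma$,
\[
N_{s_\alpha}\xi-{}^{s_\alpha}\xi\,N_{s_\alpha}=k_\alpha(\xi-{}^{s_\alpha}\xi)/\alpha,\qquad N_\gamma\xi N_\gamma^{-1}={}^\gamma\xi .
\]
This is the algebra of \cite{AMS} with $\mathbf r$ specialized to a number $r$ and $k=cr$. An irreducible $\C[\cW,\natural]$-module will be called a \emph{type}. Central characters are characters of $\cO(\mf t)^\cW$, that is, $\cW$-orbits in $\mf t$.

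Let $\mf a^+$ be the closed dominant chamber, let $\mf a^-=\{x\in\mf a:\inp{x}{\mf a^+}\le0\}$, and let $\mf a^{--}$ be the interior of $\mf a^-$ in $\mf a$. A finite dimensional module $M$ is \emph{tempered} if the set $\Wt(M)$ of its $\cO(\mf t)$-weights has real part in $\mf a^-$, and \emph{discrete series} if it has real part in $\mf a^{--}$. To handle complex parameters we use the real linear map $\Re_\epsilon=\Re+\epsilon\Im$, where $\epsilon>0$ is sufficiently small. Our first result is a Springer correspondence.

\begin{thmintro}\label{thm:1}
\textup{(see Theorems \ref{thm:springer} and \ref{thm:temp})}\\
To every type $\tau$ one can canonically attach an irreducible tempered $\HH_k$-module $M_\tau$. Let $\cW\mu_\tau$ be its central character and call $c(\tau)=|\Re_\epsilon\mu_\tau|$ the \emph{level} of $\tau$.
\enuma{
\item The type $\tau$ occurs once in $M_\tau$, and all other types in $M_\tau$ have level larger than $c(\tau)$.
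\item Suppose that $k$ is real. Then $c(\tau)=|\mu_\tau|$, and $\tau\mapsto M_\tau$ is a bijection onto the set of irreducible tempered modules with real central character. It is the only bijection between these sets such that $\tau$ always occurs in its image.
}
\end{thmintro}

The ordering of the levels does not depend on $\epsilon$. The types of minimal level in a module are its \emph{lowest types}.

Call $\sigma\in\mf t$ dominant if $\Re_\epsilon\sigma\in\mf a^+$ for all small $\epsilon>0$. Then $\cO(\mf t)$ and the $N_w$ with $w\in\cW_\sigma$ generate a subalgebra $\HH_k^\sigma$, the twisted graded Hecke algebra of $R_\sigma=\{\alpha\in R:\alpha(\sigma)=0\}$ and $\Gamma_\sigma$. For $\pi\in\Irr\C[\cW_\sigma,\natural]$, Theorem \ref{thm:1} provides an $\HH_k^\sigma$-module $M_\pi$, a point $\mu_\pi$ and a level $c(\pi)$. We translate the weights of $M_\pi$ by $\sigma$ and define the \emph{standard module}
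\[
E_{\sigma,\pi}=\ind_{\HH_k^\sigma}^{\HH_k}(\C_\sigma\otimes M_\pi).
\]
The twisted extended quotient $(\mf t/\!/\cW)_\natural$ is the set of $\cW$-orbits of pairs $(\sigma,\pi)$ with $\sigma\in\mf t$ and $\pi\in\Irr\C[\cW_\sigma,\natural]$. Each orbit contains a pair with $\sigma$ dominant. Here $\sigma$ plays the part of $\sigma_0$ in \cite{AMS}.

\begin{thmintro}\label{thm:2}
\textup{(see Theorem \ref{thm:param})}
\enuma{
\item $E_{\sigma,\pi}$ has a unique irreducible quotient $M_{\sigma,\pi}$, and this occurs with multiplicity one. Every other constituent is an $M_{\sigma',\pi'}$ with $c(\pi')>c(\pi)$.
\item The map $(\sigma,\pi)\mapsto M_{\sigma,\pi}$ induces a bijection $(\mf t/\!/\cW)_\natural\to\Irr(\HH_k)$.
\item $E_{\sigma,\pi}$ has central character $\cW(\sigma+\mu_\pi)$, and $\mu_\pi\in\C R_\sigma$. The modules $M_{\sigma,\pi}$, $E_{\sigma,\pi}$ and $\ind_{\C[\cW_\sigma,\natural]}^{\C[\cW,\natural]}\pi$ have the same lowest types, with the same multiplicities. Their level is $c(\pi)$.
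}
\end{thmintro}

For a real parameter function, call a type \emph{distinguished} if it is not a lowest type of any module induced from $\C[\cW_v,\natural]$ with $v\in\mf a\setminus\{0\}$.

\begin{thmintro}\label{thm:3}
\textup{(see Theorems \ref{thm:temp} and \ref{thm:ds})}
\enuma{
\item The following are equivalent: $E_{\sigma,\pi}$ is tempered; $M_{\sigma,\pi}$ is tempered; $\sigma\in i\mf a$. If they hold and $k$ is real, then $E_{\sigma,\pi}=M_{\sigma,\pi}$.
\item $M_{\sigma,\pi}$ is discrete series if and only if $\sigma=0$ and $\pi$ is distinguished for the parameter function $\Re k$.
}
\end{thmintro}

Finally, the levels determine all multiplicities of types in standard modules. Put $\omega=\sum_j(-q)^j\bigwedge^j\mf t^*$, and let $(\,,\,)$ be the $\Q(q)$-bilinear form for which the types are orthonormal.

\begin{thmintro}\label{thm:4}
\textup{(see Theorem \ref{thm:green})}\\
Filter $M_\tau$ by the subspaces $\cO(\mf t)_{\le j}\cdot\tau$, and let $Q_\tau\in\Z_{\ge0}[q]\Irr\C[\cW,\natural]$ be the graded character of the associated graded module.
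\enuma{
\item $(\omega\otimes Q_\tau,Q_{\tau'})=0$ unless $\cW\mu_\tau=\cW\mu_{\tau'}$.
\item $Q_\tau$ is the unique element of $\tau+\sum_{c(\tau')>c(\tau)}\Q(q)\,\tau'$ such that $(\omega\otimes Q_\tau,\tau')=0$ whenever $c(\tau')>c(\tau)$.
}
\end{thmintro}

In other words, the $Q_\tau$ are computed by the Lusztig--Shoji algorithm. We do not determine the multiplicities of the other irreducible constituents of standard modules.

Section \ref{sec:relation} discusses earlier work and the idea of the proof. In Section \ref{sec:category} we construct a category whose objects are the chambers of a hyperplane arrangement, and we show that it is Morita equivalent to the Hecke algebra. Section \ref{sec:reps} classifies its simple modules and deduces the four theorems.

\section{The relation with the Springer correspondence}\label{sec:relation}

For an algebra that comes from a cuspidal local system, Theorem \ref{thm:1} is a form of the generalized Springer correspondence. There $\mu_\tau$ is a multiple of the neutral element of an $\mf{sl}_2$-triple, and the triangularity reflects the closure order on nilpotent orbits. Lowest types were used in this setting by Barbasch and Moy \cite{BaMo}. For type $B_n$ with unequal parameters Slooten \cite{Slo} conjectured a Springer correspondence with Green functions. That case was treated by Ciubotaru and Kato by means of the exotic nilpotent cone, see \cite{CiKa,Kat}. The graded modules behind Theorem \ref{thm:4} form a Kostka system in the sense of Kato \cite{Kat}, who asked for an approach that reaches non-geometric cases.

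The problem of a Springer correspondence for arbitrary parameters was raised in \cite{Sol1}. The strongest previous result known to us is due to Solleveld, \cite[Theorem 6.2]{Sol2} and \cite[\S1.1]{Sol3}. For crystallographic $R$ and real $k$ he proves unitriangularity for some ordering, and he obtains a canonical bijection $\Irr(\HH_k)\to\Irr(\HH_0)$. He assumes that on every component of type $F_4$ either one parameter vanishes or the ratio of the two lies in a short list, and he expects this hypothesis to be superfluous. Theorems \ref{thm:1} and \ref{thm:2} confirm that. By the uniqueness in Theorem \ref{thm:1}.b, our Springer correspondence agrees with his whenever the latter is defined. Antor \cite{Ant} has given a geometric classification of certain simple modules in type $F_4$ with unequal parameters, using an exotic nilpotent cone. For noncrystallographic groups there are explicit results of Kriloff and Ram \cite{KrRa}, notably in rank two. To our knowledge our theorems were not known for general parameters in type $F_4$, nor for $H_3$ and $H_4$, and no uniform proof was available.

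Suppose for a moment that $k$ is real. To each chamber $x$ of the arrangement of hyperplanes $\alpha=0$ and $\alpha=k_\alpha$ we attach a projective module $P_x$. A module $M$ then has a support in $\mf a$, the union of the chambers with $\Hom(P_x,M)\neq0$. The support can be computed from the types of $M$, and also from its weights. If $M$ is irreducible, it is determined by what it looks like near a point $\lambda$ of its support closest to the origin. Near $\lambda$ the arrangement is central, so a translation removes the parameter $k$. This identifies $\Irr(\HH_k)$ with $\Irr(\HH_0)$.

Several ingredients have precedents. Categories of chambers occur in Webster's weighted KLR algebras \cite{Web} and in Liu's work on degenerate double affine Hecke algebras \cite{Liu}. Morphisms are defined by conditions on zeros and poles, as in \cite{GKV}. For Weyl groups, $P_x$ is meant as a substitute for the sheaf attached to an ideal in a Borel subalgebra, and Theorem \ref{thm:morita} is a counterpart of the fact that only Springer sheaves occur there \cite{PrSo}. Closest points underlie Hesselink's stratification \cite{Hes} and the Langlands classification \cite{Eve}, and semistable modules resemble the semicuspidal modules of KLR algebras \cite{TiWe}. None of these results is used below. Apart from standard facts, the only external input is a theorem of Chan \cite{Cha}, which is needed for Theorem \ref{thm:3}.b alone.

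\section{The chamber category of a twisted graded Hecke algebra}\label{sec:category}

There is a finite central extension $\Gamma^+$ of $\Gamma$ such that $\HH_k$ is the direct factor of the untwisted algebra of $W\rtimes\Gamma^+$ cut out by a character of $\ker(\Gamma^+\to\Gamma)$; see the proof of \cite[Proposition 2.2]{AMS}. All our constructions respect the action of this central subgroup. Hence we may and will assume that $\natural=1$.

Let $\cK$ be the vector space of $\cW$-invariant functions $R\to\C$, and let $\bk_\alpha\in\cK^*$ be evaluation at $\alpha$. Put $S=\cO(\mf t\times\cK)$ and let $F$ be its field of fractions. The elements $\alpha-\bk_\alpha$ with $\alpha\in R$ are pairwise non-associate primes of $S$, and none of them is associate to a root. Let $\HH$ be defined like $\HH_k$, but over $\cO(\cK)$ and with $\bk_\alpha$ for $k_\alpha$. It is a free $S$-module with basis $N_w$ $(w\in\cW)$. We grade $S$ by degree and $\HH$ by $\deg N_w=0$. Restriction of an $\HH$-module to $\cW$ always refers to the $N_w$.

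Throughout this section we fix a real-valued $\kappa\in\cK$.

\subsection{Definition and bases}

\begin{defn}
A \emph{datum} $D=(\cW_D,R_D,\Phi_D)$ consists of a subgroup $\cW_D\subset\cW$ and two $\cW_D$-stable subsets $R_D,\Phi_D\subset R$, such that $s_\alpha\in\cW_D$ for all $\alpha\in R_D$. Its \emph{walls} are the affine functions $\alpha$ $(\alpha\in R_D)$ and $\alpha-\kappa_\alpha$ $(\alpha\in\Phi_D)$ on $\mf a$. The two kinds are kept apart also when $\kappa_\alpha=0$. The \emph{chambers} of $D$ are the components of the set where no wall vanishes.
\end{defn}

For the full datum $(\cW,R,R)$ we omit the subscript $D$. A point of $\mf a$ is \emph{generic} if it lies in a chamber of the full datum. For generic $x,y$ put
\[
d_D(x,y)=\prod_{\substack{\alpha\in R_D\\ \alpha(x)>0>\alpha(y)}}\alpha,\qquad
e_D(x,y)=\prod_{\substack{\alpha\in\Phi_D\\ \alpha(x)>\kappa_\alpha>\alpha(y)}}(\alpha-\bk_\alpha),
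\]
and $\ell_D(x,y)=\deg d_D(x,y)$. The function $\ell_D$ is $\cW_D$-invariant and satisfies the triangle inequality.

Let $\cN_D\subset F\rtimes\cW_D$ be the algebra generated by $S$, $\cW_D$ and the Demazure operators $\partial_\alpha=\alpha^{-1}(1-s_\alpha)$ with $\alpha\in R_D$. Write $S_D=S[\alpha^{-1}:\alpha\in R_D]$ and define
\[
\cA_D(x,y)=\Big\{\sum\nolimits_w f_w w\in\cN_D:\ f_w\in e_D(x,wy)S_D\text{ for all }w\in\cW_D\Big\}.
\]
Since $e_D(x,z)$ divides $e_D(x,y)e_D(y,z)$, we have $\cA_D(x,y)\cA_D(y,z)\subset\cA_D(x,z)$. Thus $\cA_D$ is a graded linear category whose objects are the generic points. Clearly $S\subset\cA_D(x,x)$, $w\in\cA_D(wx,x)$ and $e_D(x,y)\in\cA_D(x,y)$. Moreover
\begin{equation}\label{eq:signs}
\cA_D(x,y)\text{ depends only on the signs of the }\alpha-\kappa_\alpha\ (\alpha\in\Phi_D)\text{ at }x\text{ and }y.
\end{equation}

An $\cA_D$-module $M$ consists of vector spaces $M(x)$ with an associative unital action $\cA_D(x,y)\times M(y)\to M(x)$. We identify points in the same chamber of $D$, so $M$ is just a module over the algebra $\bigoplus_{x,y}\cA_D(x,y)$, where $x,y$ run over the finitely many chambers. This algebra is finite over its central subalgebra $S^{\cW_D}$, so irreducible modules have finite dimension. If $\cO(\cK)$ acts by evaluation at $k\in\cK$, we speak of an $\cA_{D,k}$-module.

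We call $f\in\cA_D(x,y)$ \emph{$w$-adapted} if
\[
f=\pm\frac{e_D(x,wy)}{d_D(x,wy)}\,w+\sum_{\ell_D(x,w'y)<\ell_D(x,wy)}f_{w'}w' .
\]

\begin{lem}\label{lem:basis}
\enuma{
\item Let $f\in\cA_D(x,y)$ be $w$-adapted and let $f'\in\cA_D(y,z)$ be $w'$-adapted. If no wall of $D$ separates $wy$ from both $x$ and $ww'z$, then $ff'$ is $ww'$-adapted.
\item For every $w\in\cW_D$ there is a $w$-adapted $b_w\in\cA_D(x,y)$.
\item Every such family $(b_w)$ is a basis of $\cA_D(x,y)$, as left and as right $S$-module.
}
\end{lem}
\begin{proof}
(a) By the hypothesis, $d_D$ and $e_D$ are multiplicative and $\ell_D$ is additive along $x,wy,ww'z$. So the product of the leading terms has the required form. All other products are shorter, by the triangle inequality.

(b) Right multiplication by $w$ reduces the claim to $w=1$. By (a), applied along a minimal gallery, we may assume that $x$ and $y$ lie in adjacent chambers of $D$. If the hyperplane between them is $\alpha^\perp$ with $\alpha\in R_D$, then $s_\alpha y$ lies in the chamber of $x$, and we take $e_D(x,y)\partial_\alpha$. Otherwise we take $e_D(x,y)$.

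(c) Let $W_D$ be the reflection group of $R_D$, with the simple reflections determined by $x$. The Demazure operators $\partial_u$ $(u\in W_D)$ form an $S$-basis of the algebra generated by $S$ and the $\partial_\alpha$, and $\partial_u$ equals $\pm d_D(x,ux)^{-1}u$ plus shorter terms \cite[Chapter IV]{Hil}. Hence $\cN_D$ has the $S$-basis $\partial_u\gamma$, where $\gamma\in\cW_D$ satisfies $\ell_D(x,\gamma y)=0$.

Take a nonzero $f\in\cA_D(x,y)$ and let $m$ be the largest $\ell_D(x,wy)$ with $f_w\ne0$. If $w$ attains $m$, this basis shows that $f_w\in d_D(x,wy)^{-1}S$. As $f_w\in e_D(x,wy)S_D$ and $e_D(x,wy)$ is prime to all roots, $f_w$ is an $S$-multiple of the leading coefficient of $b_w$. So we can lower $m$ by subtracting left, or right, $S$-multiples of the $b_w$. Thus the $b_w$ span, and they are independent by triangularity.
\end{proof}

\begin{lem}\label{lem:weights}
Let $M$ be a finite dimensional $\cA_{D,k}$-module and let $M(x)_\nu$ be the generalized weight space for $\nu\in\mf t$. Then $\dim M(x)_\nu=\dim M(wx)_{w\nu}$ for $w\in\cW_D$. This number depends on $x$ only through the signs of the walls $\alpha-\kappa_\alpha$ with $\alpha\in\Phi_D$ and $\alpha(\nu)=k_\alpha$.
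\end{lem}
\begin{proof}
The first claim follows from the invertibility of $w\in\cA_D(wx,x)$. The elements $e_D(x,y)$ and $e_D(y,x)$ give $S$-linear maps between $M(x)$ and $M(y)$. If $x$ and $y$ have the same signs as stated, their product does not vanish at $(\nu,k)$. Then they are bijective on the $\nu$-weight spaces.
\end{proof}

\subsection{A Morita equivalence}

Call $z\in\mf a$ \emph{deep} if $|\alpha(z)|>|\kappa_\alpha|$ for all $\alpha\in R$. At such a point $\alpha-\kappa_\alpha$ and $\alpha$ have the same sign. Fix a deep point $z_0\in-\mf a^+$ and put $P_x=\cA(z_0,x)$.

\begin{thm}\label{thm:morita}
\enuma{
\item There is an isomorphism of graded algebras $\HH\to\cA(z_0,z_0)$ which is the identity on $S$, with $N_\gamma\mapsto\gamma$ for $\gamma\in\Gamma$ and $N_{s_\alpha}\mapsto\bk_\alpha\partial_\alpha-s_\alpha$ for simple $\alpha$.
\item $P_x\cong\HH\otimes_{\C[\cW]}\rho_x$ for a graded representation $\rho_x$ of $\cW$ of dimension $|\cW|$.
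\item Right multiplication gives a bijection $\cA(x,y)\to\Hom_\HH(P_x,P_y)$.
}
Consequently $M(x)=\Hom_\HH(P_x,M)$ defines an equivalence from $\HH$-modules to $\cA$-modules, with inverse $M\mapsto M(z_0)$.
\end{thm}
\begin{proof}
(a) For $\Gamma=1$ these formulas describe the action of $\HH$ on $\HH\otimes_{\C[W]}\mathrm{sgn}\cong S$. Since $F\rtimes W$ acts faithfully on $F$, they define a homomorphism to $F\rtimes W$. It is $\Gamma$-equivariant, so it extends to $\HH\to F\rtimes\cW$. The element
\[
\bk_\alpha\partial_\alpha-s_\alpha=\frac{\bk_\alpha}{\alpha}-\frac{\alpha+\bk_\alpha}{\alpha}\,s_\alpha
\]
lies in $\cA(z_0,z_0)$ and is $s_\alpha$-adapted, because $e(z_0,s_\alpha z_0)=-\alpha-\bk_\alpha$ and $d(z_0,s_\alpha z_0)=-\alpha$. Likewise $\gamma$ is $\gamma$-adapted. Applying Lemma \ref{lem:basis}.a to a reduced expression, we see that the image of each $N_w$ is $w$-adapted. Now use Lemma \ref{lem:basis}.c.

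(b) By Lemma \ref{lem:basis}, $P_x$ is a graded $\HH$-module that is free of rank $|\cW|$ over $S$. The subspace $S_{>0}P_x=\HH_{>0}P_x$ is stable under the $N_w$. Let $\rho_x$ be a graded stable complement. A basis of $\rho_x$ is an $S$-basis of $P_x$, so $\HH\otimes_{\C[\cW]}\rho_x=S\otimes\rho_x\to P_x$ is bijective.

(c) Inverting the nonzero elements of the central subalgebra $S^\cW$ turns $\HH$, $P_x$ and $P_y$ into $F\rtimes\cW$. So a homomorphism $P_x\to P_y$ is right multiplication by a unique $f=\sum f_ww\in F\rtimes\cW$. We must show that $f\in\cA(x,y)$.

Let $z=uz_0$ with $u\in W$. Then $\cA(z,x)=uP_x$, so $\cA(z,x)f\subset\cA(z,y)$. As $e(z,x)\in\cA(z,x)$, we get
\[
e(z,x)f\in\cN,\qquad e(z,x)f_w\in e(z,wy)S'\quad\text{for all }w,
\]
where $S'=S[\alpha^{-1}:\alpha\in R]$. Fix $\alpha\in R$. If we choose $z$ with $\alpha(z)<\kappa_\alpha$, then $e(z,x)$ is prime to $\alpha-\bk_\alpha$, so $f_w$ has no pole along $\alpha-\bk_\alpha$. Hence $f_w\in S'$. If $\alpha(x)>\kappa_\alpha>\alpha(wy)$, choose $z$ with $\alpha(z)>\kappa_\alpha$. Then $\alpha-\bk_\alpha$ divides $e(z,wy)$ but not $e(z,x)$, so it divides $f_w$. Thus $f_w\in e(x,wy)S'$. Finally, the coordinates of $f$ in an $S$-basis of $\cN$ lie in $S'\cap e(z_0,x)^{-1}S=S$. So $f\in\cN$, which proves (c).

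By (b), the sum of the $P_x$ over the chambers is a finitely generated projective module. It is a generator because $P_{z_0}=\HH$. Now (c) and Morita theory give the last claim.
\end{proof}

From now on we identify $\HH$-modules with $\cA$-modules.

\subsection{Induction and translation}

\begin{defn}
Let $D'\subset D$ be data, the inclusion being componentwise. Let $U$ be a component of the set where no wall of $D$ outside $D'$ vanishes. We call $(D',U)$ a \emph{window} of $D$ if $U$ is $\cW_{D'}$-stable and meets every chamber of $D'$.
\end{defn}

For generic $x,y\in U$ and $w\in\cW_{D'}$, only walls of $D'$ can separate $x$ from $wy$. Hence $\cA_{D'}(x,y)\subset\cA_D(x,y)$, and adapted elements remain adapted. For generic $x\in\mf a$, let $x_U\in U$ be a generic point in the same chamber of $D'$. Its chamber for $D$ is uniquely determined. So $(\Res_UM)(x)=M(x_U)$ defines an exact functor from $\cA_D$-modules to $\cA_{D'}$-modules. Its left adjoint $\Ind_U$ is the tensor product with the bimodule $(x,y)\mapsto\cA_D(x,y_U)$.

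If $(D'',U')$ is a window of $D'$, then $(D'',U\cap U')$ is a window of $D$, and $\Ind_{U\cap U'}=\Ind_U\Ind_{U'}$. We need two kinds of windows.
\begin{itemize}
\item For $\lambda\in\mf a$, let $D_\lambda$ consist of the stabilizer of $\lambda$ in $\cW_D$ and the walls of $D$ that vanish at $\lambda$. Let $U$ be the component that contains $\lambda$. We write $\Res_\lambda$ and $\Ind_\lambda$.
\item For $v\in\mf a$, let $D^v$ consist of the stabilizer of $v$ in $\cW_D$ and the walls of $D$ with $\alpha(v)=0$. Let $U$ be the component that contains $-tv$ for $t\gg0$. We write $\Res^v$ and $\Ind^v$.
\end{itemize}

Let $D$ be the full datum and $v\in\mf a^+$. Then $z_0$ lies in the window of $D^v$, and $D^v$ is the full datum of the parabolic subalgebra $\HH^v$. By Theorem \ref{thm:morita} for $\HH$ and $\HH^v$, the functor $\Res^v$ is restriction to $\HH^v$. So $\Ind^v$ is parabolic induction. Here we keep the parameter space $\cK$ of $\HH$. By Lemma \ref{lem:basis} this only amounts to an extension of scalars, which does not affect the modules with a given parameter $k$.

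\begin{lem}\label{lem:mackey}
Let $(D',U)$ be a window of $D$ and let $V$ be an $\cA_{D'}$-module.
\enuma{
\item There are isomorphisms of vector spaces, natural in $V$,
\[
(\Ind_UV)(x)\cong\bigoplus\nolimits_{w\in\cW_D/\cW_{D'}}V(w^{-1}x).
\]
For $x\in U$ the unit $V\to\Res_U\Ind_UV$ is the inclusion of the summand $w=1$. In particular $\Ind_U$ is exact.
\item Let $(D',U')$ be another window of $D$, and let $V$ be a finite dimensional $\cA_{D',k}$-module. Suppose that $\alpha(\nu)\ne k_\alpha$ for every weight $\nu$ of $V$ and every wall $\alpha-\kappa_\alpha$ that separates $U$ from $U'$. Then $\Ind_UV\cong\Ind_{U'}V$.
}
\end{lem}
\begin{proof}
(a) For each coset representative $w$ put $x_w=(w^{-1}x)_U$ and choose a $w$-adapted $u_w\in\cA_D(x,x_w)$. If $x\in U$, take $u_1=1$. Let $y\in U$ and $w'\in\cW_{D'}$. No wall of $D'$ separates $x_w$ from $w^{-1}x$, and no other wall of $D$ separates $x_w$ from $w'y$. By Lemma \ref{lem:basis}.a, $u_w$ times a $w'$-adapted element of $\cA_{D'}(x_w,y)$ is $ww'$-adapted. By Lemma \ref{lem:basis}.c the map
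\[
\bigoplus\nolimits_w\cA_{D'}(x_w,y)\to\cA_D(x,y),\qquad(f_w)\mapsto\sum\nolimits_wu_wf_w
\]
is bijective. It is right $\cA_{D'}$-linear, so we can tensor it with $V$.

(b) The polynomials $e=e_D(x_U,x_{U'})$ and $e'=e_D(x_{U'},x_U)$ are independent of $x$ and $\cW_{D'}$-invariant. So they define natural transformations between $\Res_U$ and $\Res_{U'}$, in both directions. Both composites are the action of the central element $ee'$ of $\cA_{D'}$, which is invertible on $V$. Hence $\Hom(V,\Res_UM)\cong\Hom(V,\Res_{U'}M)$, naturally in $M$. Now apply the Yoneda lemma.
\end{proof}

Consider the vector space
\[
T_D=\{(\mu,k)\in\mf t\times\cK:\ \cW_D\text{ fixes }\mu,\ \alpha(\mu)=k_\alpha\text{ for all }\alpha\in\Phi_D\}.
\]
Translation by $(\mu,k)\in T_D$ commutes with $\cW_D$. It fixes the polynomials $\alpha$ $(\alpha\in R_D)$ and $\alpha-\bk_\alpha$ $(\alpha\in\Phi_D)$. So it induces an automorphism of $\cA_D$ that is the identity on objects. Pulling back along it gives an equivalence
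\begin{equation}\label{eq:shift}
\{\cA_{D,k'}\text{-modules}\}\to\{\cA_{D,k'+k}\text{-modules}\},\qquad V\mapsto V[\mu,k].
\end{equation}
It preserves the spaces $V(x)$ and translates all weights by $\mu$. It commutes with restriction and induction for every window of $D$.

\section{Representations of twisted graded Hecke algebras}\label{sec:reps}

In this section $D$ is the full datum. We write $D_\lambda=(\cW_\lambda,R_\lambda,\Phi_\lambda)$ and abbreviate $\cA_{D_\lambda}$ to $\cA^\lambda$.

\subsection{Supports and standard modules}

In this paragraph $k\in\cK$ and the real $\kappa\in\cK$ are unrelated. The \emph{support} $\Sigma(M)$ of a finite dimensional $\HH_k$-module $M$ is the closure of $\{x:M(x)\neq0\}$. It is a $\cW$-stable finite union of closed chambers, and $\lambda\in\Sigma(M)$ if and only if $\Res_\lambda M\ne0$. The \emph{level} of $M$ is
\[
c(M)=\min\{|x|:x\in\Sigma(M)\},\qquad c(0)=\infty .
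\]
We regard each type $\tau$ as an $\HH_0$-module on which $\mf t^*$ acts as zero. By Theorem \ref{thm:morita}.b, $M(x)\cong\Hom_\cW(\rho_x,M)$. Therefore
\begin{equation}\label{eq:types}
c(M)=\min\{c(\tau):\tau\text{ occurs in }M\}.
\end{equation}
In Theorem \ref{thm:springer} we will see that $c(\tau)$ is the level from the introduction.

\begin{ex}
Let $R=\{\pm\alpha\}$, $\Gamma=1$ and $\kappa>0$. If $|\alpha(x)|>\kappa$, then $\rho_x$ is the regular representation. If $|\alpha(x)|<\kappa$, then $P_x=(\alpha+\bk_\alpha)\cN$ has the basis $N_{s_\alpha}+1$, $(N_{s_\alpha}+1)\alpha$, so $\rho_x$ is twice the trivial representation. Thus the trivial type has level $0$ and the sign type has support $\{|\alpha(x)|\ge\kappa\}$. The closest points of the latter form the central character of the Steinberg module of $\HH_\kappa$.
\end{ex}

The level can also be computed from the weights.

\begin{lem}\label{lem:level}
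Let $\theta:\C\to\R$ be real linear with $\theta(k)=\kappa$, and let $M\neq0$ be a finite dimensional $\HH_k$-module. Then
\[
c(M)=\min\nolimits_{\nu\in\Wt(M)}\dist(\theta\nu,\mf a^+).
\]
If $M$ has central character $\cW\nu_0$, then $c(M)\le|\theta\nu_0|$, with equality if and only if $\theta(\Wt(M))\subset\mf a^-$.
\end{lem}
\begin{proof}
If $\alpha(\nu)=k_\alpha$, then $\alpha(x)-\kappa_\alpha=\alpha(x-\theta\nu)$. When $x-\theta\nu$ lies in the interior of $-\mf a^+$, this has the sign of $\alpha(z_0)-\kappa_\alpha$. By Lemma \ref{lem:weights}, $\dim M(x)_\nu=\dim M_{w\nu}$ whenever $w\in W$ maps $x-\theta\nu$ into the interior of $-\mf a^+$. Only finitely many $\nu$ are relevant, and the $x$ for which all these $x-\theta\nu$ are regular form a dense set. Hence
\[
\Sigma(M)=\bigcup\nolimits_{\nu\in\Wt(M)}W(\theta\nu-\mf a^+),
\]
which gives the formula. For the last claim, note that $\dist(y,\mf a^+)\le|y|$ for $y\in\mf a$, with equality if and only if $y\in\mf a^-$.
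\end{proof}

An $\cA^\lambda$-module $V$ is \emph{semistable} if $V(x)=0$ whenever $\inp{x}{\lambda}<|\lambda|^2$. The equivalences \eqref{eq:shift} preserve this property.

\begin{prop}\label{prop:standard}
Let $\lambda\in\mf a$ and let $V$ be an irreducible semistable $\cA^\lambda_k$-module.
\enuma{
\item $\Ind_\lambda V$ has a unique maximal submodule, and the level of that submodule is larger than $|\lambda|$.
\item The irreducible quotient $L(\lambda,V)$ satisfies $\Res_\lambda L(\lambda,V)\cong V$. The points of its support closest to $0$ form the orbit $\cW\lambda$.
\item $(\lambda,V)\mapsto L(\lambda,V)$ is a bijection from the $\cW$-orbits of such pairs onto $\Irr(\HH_k)$.
}
\end{prop}
\begin{proof}
(a) and (b) By Lemma \ref{lem:mackey}.a, the support of $\Ind_\lambda V$ lies in the union of the sets $\{x:\inp{x}{w\lambda}\ge|\lambda|^2\}$ with $w\in\cW$. This union meets the closed ball of radius $|\lambda|$ exactly in $\cW\lambda$. If $x$ is close to $\lambda$ and $w\notin\cW_\lambda$, then $\inp{w^{-1}x}{\lambda}<|\lambda|^2$, so $V(w^{-1}x)=0$. Hence the unit $V\to\Res_\lambda\Ind_\lambda V$ is an isomorphism.

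Since $V$ is irreducible and generates $\Ind_\lambda V$, a submodule $N$ is proper if and only if $\Res_\lambda N=0$. So the sum of all proper submodules is proper. Its support avoids $\cW\lambda$, and hence the whole closed ball. Both claims follow.

(c) By (b), $L(\lambda,V)$ determines $\cW\lambda$ and then $V$. Conjugate pairs clearly give isomorphic modules. Now let $L$ be irreducible and let $\lambda$ be a point of $\Sigma(L)$ closest to $0$. Suppose that $\inp{x}{\lambda}<|\lambda|^2$. For small $t>0$, the point $\lambda+t(x-\lambda)$ is shorter than $\lambda$. It lies in the window at $\lambda$ and in the same chamber of $D_\lambda$ as $x$. So $(\Res_\lambda L)(x)=0$, and the nonzero module $\Res_\lambda L$ is semistable. Let $V$ be an irreducible submodule of it. By adjunction $L$ is a quotient of $\Ind_\lambda V$.
\end{proof}

\subsection{Comparison with the crossed product}

Fix $k\in\cK$. For a linearly independent $J\subset R$, let $\mu_J(k)$ be the point of $\C J$ at which $\alpha=k_\alpha$ for all $\alpha\in J$. Let $\Lambda_k$ be the finite set of all these points.

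If there is a nonzero semistable $\cA^\lambda$-module $V$, then $\lambda\in\Lambda_\kappa$. Indeed, by \eqref{eq:signs} the space $V(x)$ does not change when we move $x$ in a direction orthogonal to $\Phi_\lambda$. Since $\inp{x}{\lambda}$ is bounded below where $V(x)\ne0$, the point $\lambda$ lies in the span of $\Phi_\lambda$.

From now on we take
\[
\kappa=\Re_\epsilon k\qquad\text{with }\epsilon>0\text{ small}.
\]
For real $k$ this means $\kappa=k$. We have $\Re_\epsilon\mu_J(k)=\mu_J(\kappa)$, and $\Re_\epsilon$ is injective on any given finite subset of $\C$ once $\epsilon$ is small. So $\mu\mapsto\lambda=\Re_\epsilon\mu$ is a $\cW$-equivariant bijection $\Lambda_k\to\Lambda_\kappa$, and $\alpha(\mu)=k_\alpha$ if and only if $\alpha(\lambda)=\kappa_\alpha$. In particular $(\mu,k)\in T_{D_\lambda}$. We apply Proposition \ref{prop:standard} to $\HH_0$ and to $\HH_k$, with this same $\kappa$. Together with \eqref{eq:shift} it gives a bijection
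\begin{equation}\label{eq:bij}
\Irr(\HH_0)\to\Irr(\HH_k),\qquad L(\lambda,V)\mapsto L(\lambda,V[\mu,k]).
\end{equation}

None of this depends on $\epsilon$, once $\epsilon$ is small. Indeed, the signs of finitely many polynomials in $\epsilon$ determine, for all $\mu\in\Lambda_k$:
\begin{itemize}
\item the datum $D_\lambda$ and the signs of the other walls at $\lambda$;
\item which chambers of $D_\lambda$, viewed as cones with vertex $\lambda$, contain a point $x$ with $\inp{x}{\lambda}<|\lambda|^2$;
\item the ordering of the numbers $|\lambda|$.
\end{itemize}
By \eqref{eq:signs} these data determine $\cA^\lambda$, semistability and the functor $\Res_\lambda$ on $\HH$-modules, and hence also $\Ind_\lambda$. So we may decrease $\epsilon$ whenever that is convenient.

Write a type as $\tau=L(\lambda_\tau,V_\tau)$, and let $\mu_\tau\in\Lambda_k$ be the point over $\lambda_\tau$. Then $c(\tau)=|\Re_\epsilon\mu_\tau|$, and the only weight of $V_\tau=\Res_{\lambda_\tau}\tau$ is $0$. We define
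\[
K_\tau=\Ind_{\lambda_\tau}V_\tau,\qquad M_\tau=\Ind_{\lambda_\tau}(V_\tau[\mu_\tau,k]).
\]

\begin{lem}\label{lem:deform}
\enuma{
\item $K_\tau$ is the largest graded quotient of the $\HH_0$-module $\cO(\mf t)\otimes\tau$ in which all types of positive degree have level larger than $c(\tau)$.
\item Let $(\mu',k')\in T_{D_{\lambda_\tau}}$ and $X=\Ind_{\lambda_\tau}(V_\tau[\mu',k'])$. Then $X\cong K_\tau$ as $\cW$-representations, and $X$ is generated by its unique copy of $\tau$. For the filtration by the subspaces $\cO(\mf t)_{\le j}\cdot\tau$, the associated graded module is $K_\tau$.
}
\end{lem}
\begin{proof}
(a) Place $\tau$ in degree $0$. Then $V_\tau$ and $K_\tau$ are graded, and the counit $K_\tau\to\tau$ is a graded surjection. By Proposition \ref{prop:standard}.a its kernel is the unique maximal submodule and has level larger than $c(\tau)$. So $K_\tau$ is generated by a copy of $\tau$ in degree $0$, and by \eqref{eq:types} it is a quotient as described. If $Y$ is another nonzero such quotient, then $\Res_{\lambda_\tau}Y=V_\tau$. Adjunction gives a graded map $K_\tau\to Y$ which is bijective in degree $0$, and therefore surjective.

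(b) Let $t$ be a variable of degree $1$, and let $\cA^{\lambda_\tau}$ act on $V_\tau\otimes\C[t]$ through translation by $t(\mu',k')$. The induced module $\tilde X$ is a graded $\HH\otimes\C[t]$-module. By Lemma \ref{lem:mackey}.a it is free of finite rank over $\C[t]$, with $\tilde X/t\tilde X=K_\tau$ and $\tilde X/(t-1)\tilde X=X$. By (a) and the graded Nakayama lemma, $\tilde X=\cO(\mf t)[t]\cdot\tau$. So its degree $j$ part $\tilde X_j$ maps isomorphically onto $\cO(\mf t)_{\le j}\cdot\tau\subset X$, while $\tilde X_j/t\tilde X_{j-1}$ is the degree $j$ part of $K_\tau$.
\end{proof}

\begin{thm}\label{thm:springer}
$M_\tau$ is irreducible and tempered, with central character $\cW\mu_\tau$. It contains $\tau$ once, and all its other types have level larger than $c(\tau)$.
\end{thm}
\begin{proof}
The central character is clear from the definition, and the claim about types is contained in Lemma \ref{lem:deform}. By Lemma \ref{lem:level} with $\theta=\Re_\epsilon$, every nonzero submodule has level at most $|\Re_\epsilon\mu_\tau|=|\lambda_\tau|$. So the maximal submodule from Proposition \ref{prop:standard}.a is zero. As $c(M_\tau)=|\Re_\epsilon\mu_\tau|$, the same lemma gives $\Re_\epsilon\Wt(M_\tau)\subset\mf a^-$. Now let $\epsilon$ tend to $0$.
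\end{proof}

\begin{thm}\label{thm:green}
Suppose that $c(\tau')\ge c(\tau)$ and $\cW\mu_{\tau'}\ne\cW\mu_\tau$. Then $\Ext^j_{\HH_0}(K_\tau,\tau')=0$ for all $j$. Moreover Theorem \ref{thm:4} holds.
\end{thm}
\begin{proof}
By Proposition \ref{prop:standard}.b, $\Res_{\lambda_\tau}\tau'=0$. Since $\Ind_{\lambda_\tau}$ and $\Res_{\lambda_\tau}$ are exact and adjoint, the Ext-groups vanish.

By Lemma \ref{lem:deform}, $Q_\tau$ is the graded character of $K_\tau$. A minimal graded free resolution shows that
\[
\Ext^j_{\HH_0}(K_\tau,\tau')=\Hom_\cW\big(\Tor_j^{\cO(\mf t)}(\C,K_\tau),\tau'\big).
\]
By the Koszul complex, the alternating sum of the graded characters of these Tor-groups is $\omega\otimes Q_\tau$. So $(\omega\otimes Q_\tau,\tau')=0$. The same applies to every type in $K_{\tau'}$, whence $(\omega\otimes Q_\tau,Q_{\tau'})=0$. The form $(\omega\otimes\cdot\,,\cdot)$ is symmetric because $\mf t^*$ is self-dual, and Theorem \ref{thm:4}.a follows. The Gram matrix of this form on any set of types is the identity modulo $q$, so it is invertible over $\Q(q)$. That gives the uniqueness in Theorem \ref{thm:4}.b.
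\end{proof}

\subsection{Parametrization of irreducible representations}

Let $\sigma\in\mf t$ be dominant and let $\pi\in\Irr(\cW_\sigma)$. We take $\epsilon$ so small that $v=\Re_\epsilon\sigma$ lies in $\mf a^+$ and $\cW_v=\cW_\sigma$. Then $R_v=R_\sigma$, and $D^v$ is the full datum of $\HH^\sigma$. The previous paragraph, applied to $\HH_k^\sigma$, provides
\[
\mu=\mu_\pi\in\Lambda_k\cap\C R_\sigma,\qquad\lambda=\Re_\epsilon\mu,
\]
and an irreducible semistable module $V_\pi$ for the datum $D''=(D^v)_\lambda=(D_\lambda)^v$. Note that $(\sigma,0)\in T_{D^v}$. We define an $\cA_0^\lambda$-module and an $\HH_0$-module by
\[
V=\Ind^v(V_\pi[\sigma,0]),\qquad E^0_{\sigma,\pi}=\ind_{\HH_0^\sigma}^{\HH_0}(\C_\sigma\otimes K_\pi).
\]

\begin{thm}\label{thm:param}
The module $V$ is irreducible and semistable, and
\[
E_{\sigma,\pi}\cong\Ind_\lambda(V[\mu,k]),\qquad E^0_{\sigma,\pi}\cong\Ind_\lambda V .
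\]
Moreover Theorem \ref{thm:2} holds.
\end{thm}
\begin{proof}
By Lemma \ref{lem:mackey}.a, $V(x)\cong\bigoplus_wV_\pi(w^{-1}x)$, where $w$ runs over $\cW_\lambda/(\cW_\lambda\cap\cW_\sigma)$. These $w$ fix $\lambda$, so $V$ is semistable.

Let $N$ be a nonzero quotient of $V$. By adjunction $V_\pi[\sigma,0]$ embeds in $\Res^vN$. So $\dim N(x)_\sigma\ge\dim V_\pi(x)$ for $x$ in the window. By Lemma \ref{lem:weights} both sides depend only on the chamber of $x$ for $D''$, so this holds for all $x$. The weights $w\sigma$ are distinct, and hence
\[
\dim N(x)\ge\sum\nolimits_w\dim N(w^{-1}x)_\sigma\ge\sum\nolimits_w\dim V_\pi(w^{-1}x)=\dim V(x).
\]
Thus $N=V$, and $V$ is irreducible.

Put $V'=V_\pi[\sigma+\mu,k]$. Its only weight is $\nu=\sigma+\mu$. Translation commutes with induction, so
\[
E_{\sigma,\pi}=\Ind^v\Ind_\lambda V',\qquad\Ind_\lambda(V[\mu,k])=\Ind_\lambda\Ind^vV'.
\]
These modules are induced through two windows of $D$ with datum $D''$. The first contains $\lambda-tv$ for $t\gg0$, the second for small $t>0$. If a wall $\alpha-\kappa_\alpha$ separates them, then $\alpha(v)\neq0$ and $\alpha(\lambda)-\kappa_\alpha=t\alpha(v)$ for some $t>0$. Then
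\[
\Re_\epsilon(\alpha(\nu)-k_\alpha)=(1+t)\alpha(v)\ne0 .
\]
So the two modules are isomorphic by Lemma \ref{lem:mackey}.b. The same argument applies to $V_\pi[\sigma,0]$, because $\alpha(\sigma)\ne0$ for these walls. It gives $E^0_{\sigma,\pi}\cong\Ind_\lambda V$.

By Proposition \ref{prop:standard}, $E_{\sigma,\pi}$ has the unique irreducible quotient $M_{\sigma,\pi}=L(\lambda,V[\mu,k])$. This has level $|\lambda|=c(\pi)$, and all other constituents have larger level. By Clifford theory, the modules
\[
I_{\sigma,\pi}=\ind_{\HH_0^\sigma}^{\HH_0}(\C_\sigma\otimes\pi)
\]
are irreducible and give a bijection $\mf t/\!/\cW\to\Irr(\HH_0)$. As $I_{\sigma,\pi}$ is a quotient of $E^0_{\sigma,\pi}$, it equals $L(\lambda,V)$. So \eqref{eq:bij} sends $I_{\sigma,\pi}$ to $M_{\sigma,\pi}$. This proves parts (a) and (b) of Theorem \ref{thm:2}.

The central character of $E_{\sigma,\pi}$ is that of $V'$, namely $\cW(\sigma+\mu)$. By Lemma \ref{lem:deform}, $E_{\sigma,\pi}$ and $E^0_{\sigma,\pi}$ have the same restriction to $\cW$. The kernels of $E_{\sigma,\pi}\to M_{\sigma,\pi}$ and $E^0_{\sigma,\pi}\to I_{\sigma,\pi}$ have level larger than $c(\pi)$. With \eqref{eq:types} this proves part (c).
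\end{proof}

\subsection{Tempered representations and the discrete series}

\begin{thm}\label{thm:temp}
Let $X$ be $E_{\sigma,\pi}$ or $M_{\sigma,\pi}$.
\enuma{
\item $X$ is tempered if and only if $\sigma\in i\mf a$.
\item If $k$ is real and $\sigma\in i\mf a$, then $E_{\sigma,\pi}=M_{\sigma,\pi}$.
\item Theorem \ref{thm:1}.b holds.
}
\end{thm}
\begin{proof}
(a) For all small $\epsilon$ we have $c(X)=|\Re_\epsilon\mu_\pi|$. Apply Lemma \ref{lem:level} with $\theta=\Re_\epsilon$ and let $\epsilon$ tend to $0$. This gives
\[
\min\nolimits_{\nu\in\Wt(X)}\dist(\Re\nu,\mf a^+)=|\Re\mu_\pi| .
\]
Since $\Re\mu_\pi\in\R R_\sigma$ is orthogonal to $\Re\sigma$, every weight satisfies $|\Re\nu|^2=|\Re\sigma|^2+|\Re\mu_\pi|^2$. The module $X$ is tempered if and only if the above minimum equals this common value of $|\Re\nu|$. That happens precisely when $\Re\sigma=0$.

(b) By Lemma \ref{lem:level} with $\theta=\Re$, every constituent of $E_{\sigma,\pi}$ has level at most $|\Re(\sigma+\mu_\pi)|=c(\pi)$. Now use Theorem \ref{thm:2}.a.

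(c) For real $k$ all $\mu_\pi$ are real. By (a) and Theorem \ref{thm:2}.c, $M_{\sigma,\pi}$ is tempered with real central character if and only if $\sigma=0$. As $M_{0,\tau}=M_\tau$, we get the bijection. Its uniqueness follows from the unitriangularity in Theorem \ref{thm:springer}.
\end{proof}

For the discrete series we use the following theorem of Chan \cite[Theorem 1.2]{Cha}, valid for all finite Coxeter groups and all complex parameters. \emph{Suppose that $\Gamma=1$ and that $R$ spans $\mf a$. If $X$ is irreducible tempered and $Y$ is irreducible discrete series, then $\Ext^j_{\HH_k}(X,Y)=0$ for $j>0$.}

If $R$ does not span $\mf a$, there are no discrete series. Otherwise the vanishing extends to modules of finite length, and then to arbitrary $\Gamma$ by taking $\Gamma$-invariants in the Ext-groups. The anti-involution $N_w\mapsto N_w^{-1}$, $\xi\mapsto\xi$ gives a duality that preserves weights, so also $\Ext^1_{\HH_k}(Y,X)=0$. Therefore
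\begin{equation}\label{eq:summand}
\text{a discrete series constituent of a tempered module is a direct summand.}
\end{equation}

\begin{thm}\label{thm:ds}
$M_{\sigma,\pi}$ is discrete series if and only if $\sigma=0$ and $\pi$ is distinguished for $\Re k$.
\end{thm}
\begin{proof}
An element of $\mf a^-$ lies in $\mf a^{--}$ if and only if it is not orthogonal to any $v\in\mf a^+\setminus\{0\}$. Suppose that $M_{\sigma,\pi}$ is discrete series. Then $\sigma\in i\mf a$, so $\Im\sigma\in\mf a^+$. By Frobenius reciprocity $M_{\sigma,\pi}$ has a weight in $\sigma+\C R_\sigma$, and its real part is orthogonal to $\Im\sigma$. Hence $\sigma=0$. It remains to decide when $M_\tau$ is discrete series.

First suppose that $k$ is real. For $v\in\mf a^+\setminus\{0\}$ and $\pi\in\Irr(\cW_v)$ put $X_{v,\pi}=\ind_{\HH_k^v}^{\HH_k}M_\pi$. This has the same restriction to $\cW$ as $E_{v,\pi}$. So it has level $|\mu_\pi|$ and the same lowest types as $\ind_{\cW_v}^\cW\pi$. Its central character is $\cW\mu_\pi$, so it is tempered by Lemma \ref{lem:level}. Its constituents are therefore modules $M_\tau$ with $c(\tau)=|\mu_\pi|$, and $M_\tau$ occurs if and only if $\tau$ is a lowest type of $\ind_{\cW_v}^\cW\pi$. Thus $\tau$ is distinguished if and only if $M_\tau$ occurs in no $X_{v,\pi}$.

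If $M_\tau$ is discrete series and occurs in $X_{v,\pi}$, then it is a quotient, by \eqref{eq:summand}. By Frobenius reciprocity it has a weight in $\R R_v\subset v^\perp$, a contradiction. Conversely, suppose that $M_\tau$ is not discrete series. Then it has a weight orthogonal to some $v\in\mf a^+\setminus\{0\}$. The linear function $\inp{\cdot}{v}$ is central in $\HH_k^v$, so the weight spaces for weights in $v^\perp$ form an $\HH_k^v$-submodule. Take an irreducible submodule of it. Its weights lie in $\mf a^-\cap v^\perp$, which is the cone spanned by the negative roots of $R_v$. By Theorem \ref{thm:1}.b it is some $M_\pi$, and then $M_\tau$ is a quotient of $X_{v,\pi}$. This settles the real case.

Now let $k$ be complex. We denote the modules and levels for the parameter function $\Re k$ by $M'_\tau$ and $c'(\tau)$. It suffices to show that $M_\tau$ is discrete series if and only if $M'_\tau$ is so. The space $T_{D_{\lambda_\tau}}$ is defined over $\R$, so we can form the continuous family
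\[
Y_{\tau,t}=\Ind_{\lambda_\tau}\big(V_\tau[\Re\mu_\tau+it\Im\mu_\tau,\ \Re k+it\Im k]\big),\qquad t\in[0,1].
\]
The real parts of its weights lie in the finite set $\cW\Re\mu_\tau$, so they do not depend on $t$. As $Y_{\tau,1}=M_\tau$, the $\HH_{\Re k}$-module $Y_\tau=Y_{\tau,0}$ is tempered, and it is discrete series if and only if $M_\tau$ is so. Its constituents are modules $M'_{\tau'}$ with $c'(\tau')=|\Re\mu_\tau|$. By Lemma \ref{lem:deform} it contains $\tau$. So $c'(\tau)\ge|\Re\mu_\tau|$, and if equality holds then $M'_\tau$ is a constituent of $Y_\tau$.

By unitriangularity, the $Y_\tau$ and the $M'_\tau$ restrict to two bases of the Grothendieck group of $\cW$. We just saw that the transition matrix is block diagonal. So every real number occurs equally often as $c'(\tau)$ and as $|\Re\mu_\tau|$. This forces equality for all $\tau$, and $M'_\tau$ is a constituent of $Y_\tau$.

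If $Y_\tau$ is discrete series, then so is $M'_\tau$. If $M'_\tau$ is discrete series, then by \eqref{eq:summand} it is a direct summand of $Y_\tau$. It contains the unique copy of $\tau$, which generates $Y_\tau$ by Lemma \ref{lem:deform}.b. Hence $Y_\tau=M'_\tau$ is discrete series.
\end{proof}

\end{document}
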